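\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bp}{\operatorname{bp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}

\title{The Graham--Pollak problem for hypergraphs of even uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_r(n)$ denote the least number of complete $r$-partite $r$-graphs that partition the complete $r$-graph on $n$ vertices. The problem of determining $f_r(n)$ goes back to Aharoni and Linial. Alon found its order of magnitude in 1986, leaving the leading constant open for every $r\ge4$. We determine this constant for all even $r$, showing that $f_{2k}(n)=(2+o(1))\binom nk/\binom{2k}k$. For odd $r$ we determine it to within a factor of $2r$. We also show that the least number of products of bicliques partitioning $E(K_n)\times E(K_n)$ is $(\frac12+o(1))n^2$, which settles asymptotically a problem of Leader, Mili\'cevi\'c and Tan.
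\end{abstract}

\section{Introduction}

Given disjoint sets $X_1,\dots,X_r$, the \emph{block} with these parts is the family of all $r$-sets having one element in each $X_s$. Thus a block is a complete $r$-partite $r$-graph, and for $r=2$ it is a biclique. For a family $\cH$ of $r$-sets, we write $\bp(\cH)$ for the least number of blocks that partition $\cH$. If $\cH$ and $\cH'$ have disjoint ground sets, we put $\cH\times\cH'=\{e\cup e':e\in\cH,\ e'\in\cH'\}$. A product of blocks is a block, so $\bp(\cH\times\cH')\le\bp(\cH)\bp(\cH')$. This paper concerns the value of $\bp$ on complete hypergraphs and on products of complete graphs.

\subsection{Block partitions of $K_n^{(r)}$}

Let $K_n^{(r)}$ be the family of all $r$-subsets of $[n]$, and let $f_r(n)=\bp(K_n^{(r)})$. The theorem of Graham and Pollak \cite{GP} says that $f_2(n)=n-1$, and Aharoni and Linial (see \cite{Alon}) asked what happens for larger $r$. In 1986, Alon \cite{Alon} proved that $f_3(n)=n-2$ and that, for fixed $r$ and $k=\lfloor r/2\rfloor$,
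\begin{equation}\label{eq:alon}
\left(\frac{2}{\binom{2k}{k}}-o(1)\right)\binom nk\le f_r(n)\le\binom nk .
\end{equation}
The lower bound comes from linear algebra, and we recall its proof in the Appendix. For the upper bound, list each $r$-set in increasing order and group the sets by their entries in the even positions. Write $c_r=\limsup_{n\to\infty} f_r(n)/\binom n{\lfloor r/2\rfloor}$.

\begin{problem}\label{prob}
Determine $f_r(n)$ asymptotically for fixed $r\ge4$.
\end{problem}

Cioab\u a, K\"undgen and Verstra\"ete \cite{CKV} and Cioab\u a and Tait \cite{CT} improved the lower-order terms in (\ref{eq:alon}). The first change to the leading term is due to Leader, Mili\'cevi\'c and Tan \cite{LMT}, who proved that $c_r\le\frac{14}{15}$ for even $r\ge4$. Leader and Tan \cite{LT} then showed that $c_{295}<1$ and that $c_r\le\frac r2(\frac{14}{15})^{r/4}+o(1)$ as $r\to\infty$. Babu and Vishwanathan \cite{BV} obtained $c_{113}<1$ and better bounds for small even $r$. To our knowledge, the best estimate in the first open case has remained $\frac13\le c_4\le\frac{14}{15}$.

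In Section \ref{sec:even}, we solve Problem \ref{prob} for every even $r$. The lower bound in (\ref{eq:alon}) turns out to be sharp, so that, for example, $f_4(n)\sim n^2/6$.

\begin{thm}\label{thm:even}
For every fixed $k\ge2$,
$$f_{2k}(n)=\left(\frac{2}{\binom{2k}{k}}+o(1)\right)\binom nk .$$
\end{thm}

For odd $r$ we do not find the exact constant. In Section \ref{sec:odd}, we locate it to within a factor of $2r-4$.

\begin{thm}\label{thm:odd}
For every $k\ge3$,
$$\frac{2}{\binom{2k}{k}}\le c_{2k+1}\le\frac{2k}{\binom{2k-2}{k-1}} .$$
\end{thm}

In particular, $c_r\le\frac25$ for all odd $r\ge9$, and $c_r^{1/r}\to\frac12$ as $r\to\infty$. Our results do not decide whether $c_5<1$ or $c_7<1$.

The plan of the proof comes from Rohatgi, Urschel and Wellens \cite{RUW}, who showed that the linear algebra bound for exact multiple biclique covers of $K_n$ is asymptotically sharp. They begin with a design in which the multiplicity of an edge depends only on the coordinates where its ends agree, and they finish by padding with stars. We also use a design followed by star padding, but divide the cost in the opposite way. Here the design supplies the main term, and the padding is cheap because its stars can be blown up along a coordinate. Graphs defined by patterns of agreement, and this use of blow-ups, also appear in the work of Huang and Sudakov \cite{HS}, which builds on a construction of Razborov \cite{Raz}.

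\subsection{Block partitions of products of complete graphs}

Let $g_k(n)$ be the least number of products of $k$ bicliques that partition $E(K_n)^k$. The function $g_2$ was introduced in \cite{LMT}, where the problem of finding its asymptotics was posed, and where the bound on $c_4$ was deduced from the second of the inequalities
$$\left(\tfrac12-o(1)\right)n^2\le g_2(n)\le\left(\tfrac{14}{15}+o(1)\right)n^2 .$$
A restricted form of our construction closes this gap.

\begin{thm}\label{thm:prod}
For every fixed $k\ge2$, $g_k(n)=(2^{1-k}+o(1))n^k$.
\end{thm}

\section{A polynomial identity}\label{sec:identity}

We first solve an algebraic version of the problem, in which cancellation is allowed. Fix $k\ge2$ and put $h=\frac12\binom{2k}k$. Given a finite set $U$, take variables $x_{i,u}$ and $y_{i,u}$ for $i\in[k]$ and $u\in U$. A monomial is \emph{full} if it has the form $\prod_{i=1}^k x_{i,u_i}y_{i,u_i'}$. We write $[P]$ for the sum of the full terms of a polynomial $P$.

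\begin{definition}
A product $L_1L_2\cdots L_{2k}$ of linear forms with integer coefficients is \emph{admissible} over $U$ if there are sets $O_1,\dots,O_k\subseteq U$ such that
$$L_i=\sum_{u\in O_i}(x_{i,u}+y_{i,u})\qquad\text{for all } i\in[k].$$
The forms $L_{k+1},\dots,L_{2k}$ are unrestricted.
\end{definition}

We want to express
$$I_U=\prod_{i=1}^k\sum_{u\in U}x_{i,u}y_{i,u}$$
as a sum of about $|U|^k/h$ polynomials $[P]$ with $P$ admissible. As in Pan's trilinear aggregation \cite{Pan}, one product will do the work of several, and the unwanted terms will be removed afterwards at a lower cost. Call a full monomial \emph{aligned} if the multiset $\{u_i,u_i'\}$ is the same for every $i$.

\begin{lem}\label{lem:agg}
Let $C$ be a positive multiple of $h$. There are $C/h+h-1$ admissible products $P_j$ over $\Z_C$ such that
$$\sum_j[P_j]=\sum_{\alpha\in\Z_C}\prod_{i=1}^k x_{i,\alpha}y_{i,\alpha}+F,$$
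where $F$ is an integer combination of full monomials that are not aligned.
\end{lem}

\begin{proof}
For $\alpha\ne\beta$, put $E_{\alpha\beta}=\prod_i(x_{i,\alpha}y_{i,\beta}+x_{i,\beta}y_{i,\alpha})$. The admissible product with $O_i=\Z_C$ and $L_{k+i}=\sum_\alpha y_{i,\alpha}$ contains each full monomial with coefficient $1$. Its aligned terms therefore add up to
$$\sum_\alpha\prod_i x_{i,\alpha}y_{i,\alpha}+\sum_{\{\alpha,\beta\}}E_{\alpha\beta},$$
where the second sum runs over the edges of the complete graph on $\Z_C$. We must cancel that sum.

We claim that, for any collection of at most $h$ vertex-disjoint bicliques on $\Z_C$, some admissible product has aligned terms adding up to $-\sum E_{\alpha\beta}$, summed over the edges of these bicliques. The $k$-subsets of $[2k]$ form $h$ complementary pairs. Give each biclique its own pair $\{S,[2k]\setminus S\}$, and set $S(\alpha)=S$ on one of its sides and $S(\alpha)=[2k]\setminus S$ on the other. For each $k$-set $S$, choose a bijection $\phi_S:[k]\to S$ that fixes $S\cap[k]$ pointwise. Starting from $2k$ zero forms, add $x_{i,\alpha}+y_{i,\alpha}$ to the form with index $\phi_{S(\alpha)}(i)$, for every $i\in[k]$ and every vertex $\alpha$ of the bicliques. Since $\phi_S(i)\le k$ forces $\phi_S(i)=i$, the resulting product is admissible.

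The variables $x_{i,\alpha}$ and $y_{i,\alpha}$ occur in at most one factor, the same for both, so $\prod_i x_{i,\alpha}y_{i,\alpha}$ does not appear. A monomial of $E_{\alpha\beta}$ must draw its variables from the factors indexed by $S(\alpha)$ and by $S(\beta)$. Hence it appears, with coefficient $1$, exactly when these sets are defined and complementary, that is, when $\alpha\beta$ is an edge of one of the bicliques. Changing the sign of $L_{2k}$ proves the claim.

Now divide $\Z_C$ into $h$ classes of equal size, and partition the edges inside each class into $C/h-1$ stars. Taking one star from each class at a time, we cancel these edges with $C/h-1$ products. The edges between classes split into $h-1$ bicliques, each of which needs one more product.
\end{proof}

To dispose of $F$, we use the following design. Let $\Omega$ be the set of all functions $\omega:\Z_C\to[k]$, and let $A_{i,\alpha}=\{\omega:\omega(\alpha)=i\}$. For each $\alpha$, the sets $A_{1,\alpha},\dots,A_{k,\alpha}$ partition $\Omega$ into parts of size $k^{C-1}$.

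\begin{lem}\label{lem:design}
If $\prod_i x_{i,\alpha_i}y_{i,\beta_i}$ is not aligned, then some $\omega\in\Omega$ lies in at most one member of the list $A_{1,\alpha_1},A_{1,\beta_1},\dots,A_{k,\alpha_k},A_{k,\beta_k}$, counted with multiplicity.
\end{lem}

\begin{proof}
Let $\nu(i,\alpha)$ be the multiplicity of $\alpha$ in $\{\alpha_i,\beta_i\}$. Then $\omega$ lies in $\sum_\alpha\nu(\omega(\alpha),\alpha)$ members of the list, and the average of this number over $\Omega$ is $2$. If it is never less than $2$, it is constant. Varying the single value $\omega(\alpha)$ then shows that $\nu(i,\alpha)$ does not depend on $i$, so the monomial is aligned.
\end{proof}

We can now obtain the identity.

\begin{thm}\label{thm:identity}
For every $\epsilon>0$ there are a nonempty finite set $U$ and admissible products $P_1,\dots,P_N$ over $U$ such that
$$\sum_{j=1}^N[P_j]=I_U\qquad\text{and}\qquad N\le\left(\frac1h+\epsilon\right)|U|^k .$$
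\end{thm}

\begin{proof}
Let $C$ be a multiple of $h$, let $b$ be a positive integer, and put $D=b^{k^{C-1}}$ and $U=\Z_C\times[D]$. Identify each set $[b]^{A_{i,\alpha}}$ with $[D]$, and for $z\in[b]^\Omega$ let $z[i,\alpha]\in[D]$ be the restriction of $z$ to $A_{i,\alpha}$. For fixed $\alpha$, the map $z\mapsto(z[i,\alpha])_{i\in[k]}$ is a bijection onto $[D]^k$.

For every $z\in[b]^\Omega$ and every $\tau\in\Z_C^k$ with $\tau_1=0$, make the substitution
$$x_{i,\alpha}\mapsto x_{i,(\alpha+\tau_i,\,z[i,\alpha])},\qquad y_{i,\alpha}\mapsto y_{i,(\alpha+\tau_i,\,z[i,\alpha])}$$
in Lemma \ref{lem:agg}. This is an injective renaming of variables, which preserves admissibility and commutes with $[\,\cdot\,]$. Add up the resulting $C^{k-1}D^k$ identities. The map $(\alpha,\tau,z)\mapsto((\alpha+\tau_i,z[i,\alpha]))_{i\in[k]}$ is a bijection onto $U^k$, so the main terms add up to $I_U$.

It remains to cancel the images of the terms of $F$, of which there are at most $C^{2k}$. Take one such term, and let $\omega$ be given by Lemma \ref{lem:design}. Fix $\tau$ and all values of $z$ except $z(\omega)$. At most one of the $2k$ variables in the image depends on $z(\omega)$. Summing over $z(\omega)$ therefore either multiplies the image by $b$ or replaces one variable by a sum of $b$ distinct variables. In both cases the negative of the sum can be written as
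$$\prod_{i=1}^k\Bigl(\sum_{u\in O_i}x_{i,u}\Bigr)M_i,$$
where $O_i\subseteq U$ and $M_i$ is an integer linear form in the variables $y_{i,u}$, $u\in U$. This equals $[P]$ for the admissible product with these sets $O_i$ and with $L_{k+i}=M_i$. Each term of $F$ thus costs $C^{k-1}D^k/b$ further products, and altogether
$$N\le\left(\frac1h+\frac{h-1}{C}+\frac{C^{2k-1}}{b}\right)|U|^k .$$
Choose $C$ large, and then $b$ large.
\end{proof}

\begin{remark}\label{rem:split}
Call an admissible product \emph{split} if, for each $i\in[k]$, the form $L_{k+i}$ involves only variables with first index $i$. Theorem \ref{thm:identity} holds with all products split if $h$ is replaced by $2^{k-1}$. Indeed, in Lemma \ref{lem:agg} we may use only the $2^{k-1}$ complementary pairs of sets $S$ that contain exactly one element of each $\{i,k+i\}$, and let $\phi_S(i)$ be that element. All other products in the two proofs are already split.
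\end{remark}

\section{Block partitions of complete hypergraphs}

\subsection{The main blocks}\label{sec:blocks}

We now turn the identity into a family of disjoint blocks. A block cannot have a negative coefficient, so we record signs by the parity of the number of coordinates in which two vertices differ.

Fix $\epsilon$, $U$ and $P_1,\dots,P_N$ as in Theorem \ref{thm:identity}, and fix an integer $t\ge k$. Write each of the last $k$ factors of each $P_j$ as a sum of terms $\pm x_{i,u}$ and $\pm y_{i,u}$, repeating terms as needed. For each $k$-set $T\subseteq[t]$, take a separate copy of all these expressions. The individual terms of the copies are called \emph{tokens}. A token thus has a sign and a variable, and it belongs to one set $T$, one product $P_j$ and one factor of that product.

Let $\Theta$ be the number of tokens, and put $J=\Theta^k+3$. Assign distinct nonempty sets $p(\theta)\subseteq\{2,\dots,J\}$ to the tokens so that the sign of $\theta$ is $(-1)^{|p(\theta)|}$. This is possible because there are at least $2^{J-2}-1\ge\Theta$ such sets of each parity. From now on $q\to\infty$, and implied constants may depend on everything fixed so far.

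\medskip
\noindent\textbf{The construction:} The vertex set is the disjoint union of $t$ \emph{groups} $V_1,\dots,V_t$. Each is a copy of $U\times[q]^{J+1}$ and has size $m=|U|q^{J+1}$. A vertex $v$ has a \emph{label} $u(v)\in U$ and \emph{coordinates} $v_0,v_1,\dots,v_J$. For two vertices, or points of $[q]^{J+1}$, put
$$\Delta(v,w)=\{\ell\in[J]:v_\ell\ne w_\ell\}.$$
Note that $\Delta$ ignores coordinate $0$.

Let $T=\{a_1<\dots<a_k\}$ and let $\theta$ be a token of $T$. A vertex $w\in V_{a_i}$ \emph{fits $\theta$ at} a point $z\in[q]^{J+1}$ if $\Delta(z,w)=p(\theta)$ and one of the following holds:
\begin{itemize}
\item the variable of $\theta$ is $x_{i,u(w)}$, and $w_0<z_0$;
\item the variable of $\theta$ is $y_{i,u(w)}$, and $w_0>z_0$.
\end{itemize}
For each product $P_j=L_1\cdots L_{2k}$ and each choice of $z^1,\dots,z^k\in[q]^{J+1}$, form a block as follows. For $i\le k$, part $i$ consists of the vertices of $V_{a_i}$ with coordinates $z^i$ and label in $O_i$. For $s>k$, part $s$ consists of all $w\in V_{a_i}$, over all $i\in[k]$, that fit at $z^i$ some token of $T$ belonging to the factor $L_s$ of $P_j$. The parts are disjoint because the sets $p(\theta)$ are distinct and nonempty. Blocks with an empty part are discarded.

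Let $\cD_T$ be the union of the blocks formed for $T$. There are at most
\begin{equation}\label{eq:count}
Nq^{k(J+1)}\le(1/h+\epsilon)m^k
\end{equation}
of these blocks, and every set in $\cD_T$ meets exactly the groups indexed by $T$.

\begin{lem}\label{lem:disjoint}
The construction has the following properties.
\begin{enumerate}
\item[(a)] No $2k$-set lies in two of the blocks.
\item[(b)] No set in $\cD_T$ contains distinct vertices $v,w$ of one group with $\Delta(v,w)=\emptyset$.
\item[(c)] If $e\in\cD_T$ and $e'\in\cD_{T'}$ have the same intersection with some group, and this intersection has at least two vertices, then $T=T'$.
\end{enumerate}
\end{lem}

\begin{proof}
Given a set $e$ in one of the blocks, call its vertex in part $i\le k$ the \emph{anchor} of $e$ in $V_{a_i}$. The other vertices of $e\cap V_{a_i}$ fit tokens at the coordinates of the anchor. These tokens are distinct, since they belong to different factors. The sets $\Delta$ between the anchor and the vertices of $e\cap V_{a_i}$ are therefore all different, which gives (b).

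Suppose that $e$ and $e'$, each in a specified block, have the same nonempty intersection with a group, and let $v$ and $v'$ be their anchors there. If $v\ne v'$, then $v'$ fits a token at $v$ and $v$ fits a token at $v'$. Both tokens have $p(\theta)=\Delta(v,v')$, so they coincide. This forces both $v_0<v_0'$ and $v_0'<v_0$, which is impossible. Hence $v=v'$. Any further vertex $w$ of the intersection now determines a token through $\Delta(v,w)$, so the two blocks have the same $T$ and $j$. This proves (c). When $e=e'$, the argument applies in every group that $e$ meets and recovers $T$, $j$ and $z^1,\dots,z^k$, which proves (a).
\end{proof}

\subsection{Padding}

We need two estimates for the sets left uncovered. The first handles sets that meet several groups in an odd number of vertices.

Call two $r$-tuples of vertices \emph{similar} if corresponding entries have the same group and label and, in each of the $J+1$ coordinates, the entries of the two tuples are in the same relative order, ties included. A family of $r$-sets is \emph{invariant} if the tuples that enumerate its members form a union of similarity classes. Each $\cD_T$ is invariant, because membership depends only on groups, labels and comparisons between coordinates. Unions and differences of invariant families are invariant.

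\begin{lem}\label{lem:oddpad}
Fix $r$ and $d$. If $\cH$ is an invariant family of $r$-sets, each meeting at least $d$ groups in an odd number of vertices, then $\bp(\cH)=O(m^{(r-d)/2})$.
\end{lem}

\begin{proof}
Order the vertices lexicographically by group, label and coordinates. The increasing tuples that enumerate members of $\cH$ form a union of $O(1)$ similarity classes. Consider one class, with $r_a$ entries in $V_a$. It is described by a separate condition for each group $a$ and each coordinate. This condition says that the $r_a$ values, listed in a suitable fixed order, satisfy a given chain of relations $<$ and $=$. Once the values in the even positions of the chain are fixed, the others vary independently.

The class therefore splits into at most $q^{(J+1)\sum_a\lfloor r_a/2\rfloor}\le m^{(r-d)/2}$ nonempty Cartesian products $X_1\times\dots\times X_r$. Each consists of increasing tuples, so its factors are disjoint and it is a block.
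\end{proof}

The second estimate is where the identity is used. It relies on a fact about matchings in the cube, which we prove in the Appendix. Let $Q$ be the family of all subsets of $[J]$, and let $Q^-=Q\setminus\{\{1\}\}$. Two points of $Q^k$ are adjacent if one is obtained from the other by adding a single element to a single component. The sign of $p=(p_1,\dots,p_k)$ is $\sgn(p)=(-1)^{|p_1|+\dots+|p_k|}$.

\begin{lem}\label{lem:match}
Let $k\ge2$ and $W=W_1\times\dots\times W_k$, where each $W_i$ is $Q$ or $Q^-$. Let $Z\subseteq W$ consist of at most $J-3$ points, all of whose components are nonempty subsets of $\{2,\dots,J\}$. Suppose that $\sum_{p\in Z}\sgn(p)$ equals $1$ if every $W_i$ is $Q^-$, and equals $0$ otherwise. Then $W\setminus Z$ has a perfect matching.
\end{lem}

Let $\cB_T$ be the family of $2k$-sets with exactly two vertices in $V_a$ for each $a\in T$.

\begin{lem}\label{lem:evenpad}
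The family $\cB_T\setminus\cD_T$ can be partitioned into $O(m^k/q)$ products of $k$ bicliques.
\end{lem}

\begin{proof}
Any graph on a group can be partitioned into at most $m$ stars. Call the graph \emph{thin} if, for some coordinate $\ell$, it is the $q$-fold blow-up of a graph on the $m/q$ vertices obtained by forgetting coordinate $\ell$. A thin graph can be partitioned into at most $m/q$ blown-up stars, and these are bicliques. So it suffices to split $\cB_T\setminus\cD_T$ into $O(1)$ products of $k$ graphs, each product having a thin factor.

Divide the pairs $\{v,w\}$ of each group into three graphs:
\begin{itemize}
\item $G_0$ contains the pairs with $u(v)=u(w)$ and $\Delta(v,w)=\{1\}$;
\item $G_1$ contains the pairs with $v_0=w_0$ for which $u(v)\ne u(w)$ or $\Delta(v,w)\not\subseteq\{1\}$;
\item $G_2$ contains the rest, namely the pairs outside $G_0$ with $v_0\ne w_0$.
\end{itemize}
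The graphs $G_0$ and $G_1$ are thin, along coordinates $0$ and $1$ respectively. This splits $\cB_T$ into $3^k$ products. All of them except $G_2\times\dots\times G_2$ have a thin factor and are disjoint from $\cD_T$.

Consider a set in the remaining product, and name its two vertices in $V_{a_i}$ as $v^i,w^i$, where $v^i_0<w^i_0$. Define its \emph{monomial} and its \emph{pattern} to be
$$\mu=\prod_{i=1}^k x_{i,u(v^i)}\,y_{i,u(w^i)}\qquad\text{and}\qquad p=\bigl(\Delta(v^i,w^i)\bigr)_{i\in[k]} .$$
Fix $\mu$. The possible patterns form a set $W=W_1\times\dots\times W_k$, where $W_i=Q^-$ if $u(v^i)=u(w^i)$ and $W_i=Q$ otherwise.

A \emph{selection} consists of a product $P_j$, a variable from each of its first $k$ factors, and a token of $T$ from each of its last $k$ factors, such that the chosen terms multiply to $\pm\mu$. For each $i\in[k]$, the factor $L_i$ supplies one of the two variables of $\mu$ with first index $i$, so exactly one chosen token $\theta_i$ supplies the other. Associate with the selection the point $(p(\theta_1),\dots,p(\theta_k))$. This point determines the tokens, and hence the selection, and its sign is the sign with which the selection contributes $\mu$. If $Z$ is the set of all these points, then $|Z|\le\Theta^k=J-3$, and $\sum_{p\in Z}\sgn(p)$ is the coefficient of $\mu$ in $I_U$. That coefficient is $1$ if every $W_i$ is $Q^-$, and $0$ otherwise.

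A set with monomial $\mu$ lies in $\cD_T$ exactly when its pattern lies in $Z$. Indeed, if it lies in a block, then its anchors and the tokens fitted by its other vertices give a selection with that pattern. Conversely, given such a selection, let $z^i$ be the coordinates of $v^i$ if $\theta_i$ has a $y$-variable, and the coordinates of $w^i$ otherwise. The set then lies in the block defined by $P_j$ and $z^1,\dots,z^k$.

By Lemma \ref{lem:match}, $W\setminus Z$ has a perfect matching. Take an edge of the matching, whose ends differ in element $\ell$ of component $i$. The sets with monomial $\mu$ and one of these two patterns form a product of $k$ graphs, the $i$th of which is thin along coordinate $\ell$. There are $O(1)$ monomials and $O(1)$ matching edges, so the lemma follows.
\end{proof}

\subsection{Even uniformity}\label{sec:even}

Deleting vertices shows that $f_r(n)$ and $g_k(n)$ are nondecreasing in $n$, and the ratio of consecutive values of $m=|U|q^{J+1}$ tends to $1$. It is therefore enough to prove our upper bounds along the sequence $n=tm$, or $n=m$ in the case of $g_k$. The lower bounds are proved in the Appendix.

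\begin{proof}[Proof of Theorem \ref{thm:even}]
Take the blocks of Section \ref{sec:blocks} for all $T$. They are disjoint by Lemma \ref{lem:disjoint}(a), and by (\ref{eq:count}) there are at most $\binom tk(1/h+\epsilon)m^k$ of them. The uncovered $2k$-sets are of three kinds.

Those meeting some group in an odd number of vertices do so in at least two groups. They form an invariant family and need $O(m^{k-1})$ blocks by Lemma \ref{lem:oddpad}.

Those meeting each of $k$ groups in two vertices need $O(m^k/q)$ blocks by Lemma \ref{lem:evenpad}.

All remaining $2k$-sets meet every group evenly and meet fewer than $k$ groups, so none of them has been covered. They have at most $kt^{k-1}$ possible vectors $(r_1,\dots,r_t)$ of intersection sizes. By (\ref{eq:alon}), the sets with a given vector need at most $\prod_a m^{r_a/2}=m^k$ blocks.

With $n=tm$, we conclude that
$$f_{2k}(n)\le\left(\frac{1/h+\epsilon}{k!}+\frac kt+O(1/q)\right)n^k .$$
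Hence $c_{2k}\le1/h+\epsilon+k\cdot k!/t$. Since $\epsilon$ and $t$ were arbitrary, $c_{2k}\le1/h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prod}]
Run the construction with $t=k$ and the split products of Remark \ref{rem:split}. Parts $i$ and $k+i$ of every block now lie in $V_i$, so the blocks are products of bicliques. There are at most $(2^{1-k}+\epsilon)m^k$ of them. Lemma \ref{lem:evenpad} completes them to a partition of $\cB_{[k]}=E(K_m)^k$ with $O(m^k/q)$ further products.
\end{proof}

\subsection{Odd uniformity}\label{sec:odd}

For odd $r$ we multiply the main blocks by an elementary partition of triples. If $Y$ is an ordered set and $R$ is disjoint from it, then the triples in $Y\cup R$ with at least two elements in $Y$ are partitioned by the at most $|Y|$ blocks with parts
\begin{equation}\label{eq:triples}
\{w\in Y:w<v\},\qquad\{v\},\qquad\{w\in Y:w>v\}\cup R\qquad(v\in Y).
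\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
After shifting the index, we must show that $c_r\le(k+1)/h$ for $r=2k+3$ and $k\ge2$. Take $t\ge k+2$. A \emph{line} is a set of $q$ vertices of one group that have the same label and differ only in coordinate $0$.

For a $k$-set $T$ and $a\in[t]\setminus T$, let $R$ be the union of the groups outside $T\cup\{a\}$ if $a>\max T$, and let $R=\emptyset$ otherwise. Let $\cT_{T,a}$ be the family of triples in $V_a\cup R$ with at least two vertices in $V_a$. Let $\cC_{T,a}\subseteq\cT_{T,a}$ consist of the triples with at least two vertices on one line. Applying (\ref{eq:triples}) to each line $Y$ of $V_a$, with $(V_a\cup R)\setminus Y$ in place of $R$, gives $\bp(\cC_{T,a})\le m$. Applying it to the set of lines of $V_a$, and then replacing each line by its vertices, gives $\bp(\cT_{T,a}\setminus\cC_{T,a})\le m/q$.

We claim that the families $\cC_{T,a}\times\cD_T$ are disjoint. Let $e$ belong to one of them. By Lemma \ref{lem:disjoint}(b), $V_a$ is the only group in which $e$ has two vertices on a line, so $e$ determines $a$. Some group indexed by $T$ contains at least two vertices of $e$. If also $e\in\cC_{T',a}\times\cD_{T'}$, then this group is indexed by $T'$ as well, and Lemma \ref{lem:disjoint}(c) gives $T=T'$. This proves the claim. By (\ref{eq:count}), the union of these families can be partitioned into at most
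$$(k+1)\binom t{k+1}(1/h+\epsilon)m^{k+1}$$
blocks. The union is invariant, and the uncovered $r$-sets are again of three kinds.

Those meeting at least three groups oddly need $O(m^k)$ blocks by Lemma \ref{lem:oddpad}.

The $r$-sets that meet exactly one group oddly and have at most three vertices in every group are partitioned by the families $\cT_{T,a}\times\cB_T$. Every triple of $\cC_{T,a}$ meets exactly one group oddly, so a member of $\cC_{T,a}\times\cD_T$ with only one odd intersection lies in $\cT_{T,a}\times\cB_T$. The uncovered part of the latter family is therefore
$$\bigl((\cT_{T,a}\setminus\cC_{T,a})\times\cB_T\bigr)\ \cup\ \bigl(\cC_{T,a}\times(\cB_T\setminus\cD_T)\bigr).$$
Since $\bp(\cB_T)\le m^k$, Lemma \ref{lem:evenpad} shows that this needs $O(m^{k+1}/q)$ blocks.

All remaining $r$-sets meet exactly one group oddly and have at least four vertices in some group, so none of them has been covered. Such a set has two or more vertices in at most $k$ groups. These groups and their intersection sizes can be chosen in at most $(rt)^k$ ways. There is at most one further vertex, which ranges over the union of the other groups and can be given a single part. By (\ref{eq:alon}), each choice needs at most $m^{k+1}$ blocks.

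Adding up and letting $q\to\infty$, we obtain
$$c_r\le(k+1)\left(\frac1h+\epsilon\right)+\frac{(k+1)!\,r^k}{t} .$$
The theorem follows, since $\epsilon$ and $t$ were arbitrary.
\end{proof}

\section*{Appendix}

\subsection*{Proof of the lower bounds}

These arguments are known (see \cite{Alon,CKV,LMT}), and we include them for completeness. Suppose that a graph is partitioned into $d$ bicliques. Its adjacency quadratic form vanishes on every real function that sums to zero over a chosen side of each biclique. Hence any subspace on which the form is definite has dimension at most $d$.

Consider first the graph on the $k$-subsets of $[n]$ in which disjoint sets are adjacent. A block with $2k$ parts gives $h$ bicliques of this graph, one for each division of its parts into two halves. So the graph can be partitioned into $hf_{2k}(n)$ bicliques. Let $\varphi$ satisfy $\sum_{A\supseteq S}\varphi(A)=0$ for every $(k-1)$-set $S$, and hence for every smaller $S$. By inclusion--exclusion,
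$$\sum_{A\cap B=\emptyset}\varphi(A)\varphi(B)=\sum_S(-1)^{|S|}\Bigl(\sum_{A\supseteq S}\varphi(A)\Bigr)^2=(-1)^k\sum_A\varphi(A)^2 .$$
Therefore $hf_{2k}(n)\ge\binom nk-\binom n{k-1}$. Taking the link of a vertex gives $f_{2k+1}(n)\ge f_{2k}(n-1)$, and the lower bound in (\ref{eq:alon}) follows.

Next consider the graph on $[n]^k$ in which tuples are adjacent when they differ in every coordinate. A product of $k$ bicliques gives $2^{k-1}$ bicliques of this graph. Its adjacency matrix is the $k$th tensor power of that of $K_n$, and so has the eigenvalue $(-1)^k$ with multiplicity at least $(n-1)^k$. Thus $2^{k-1}g_k(n)\ge(n-1)^k$. \qed

\subsection*{Proof of Lemma \ref{lem:match}}

Let $W'=\{p\in W:p_1\not\subseteq\{1\}\}$ and $H=\{p\in W':1\notin p_1\}$. Then $Z\subseteq H$, and $W'$ consists of $H$ and a copy of $H$, obtained by adding the element $1$ to $p_1$.

We first match the points of $W\setminus W'$. Given such a point $p$, find the least $i$ for which $W_i=Q$ or $p_i\ne\emptyset$, and toggle the element $1$ in $p_i$. The new point lies in $W\setminus W'$ and has the same least index, so this rule defines a matching. It misses a point only when every $W_i$ is $Q^-$, and then it misses only $(\emptyset,\dots,\emptyset)$. In that case, match this point with $(\{2\},\emptyset,\dots,\emptyset)$. The latter lies in $H$, has sign $-1$, and is not in $Z$ because $k\ge2$; add it to $Z$. In all cases $Z$ now has the same number $d\le J-2$ of points of each sign, and it remains to match $W'\setminus Z$.

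The graph $H$ is $(J-2)$-connected. To see this, note that it is the Cartesian product of two graphs. The first is a cube of dimension $J-1$ with one vertex removed, which is $(J-2)$-connected. The second is the connected graph $W_2\times\dots\times W_k$. After fewer than $J-2$ vertices are deleted, every copy of the first graph is still connected, and copies over adjacent points of the second are still joined by an edge.

By Menger's theorem, $H$ contains $d$ vertex-disjoint paths from the positive points of $Z$ to the negative ones. Every point of $Z$ is an end of one of these paths, and each path has an even number of vertices. Match the interior vertices of each path along the path, and do the same with all vertices of the corresponding path in the copy of $H$. Finally, match every vertex of $H$ outside the paths with its copy. This is a perfect matching of $W'\setminus Z$. \qed

\end{document}
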